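\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{thm}

\renewcommand{\o}{{\mathcal O}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\bl}{\bar\lambda}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}

\begin{document}

\title{Asymptotic stability is not an open condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}\medskip

We construct a smooth projective fivefold and a family of polarizations on it, parametrized by an elliptic curve, which is asymptotically Chow stable exactly at the nontorsion points. Thus asymptotic stability is neither open nor constructible in smooth families, and it is not determined by the numerical class of the polarization. The same holds for Hilbert stability and for semistability.

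\bigskip

Let $L$ be an ample line bundle on a projective variety $X$. Following Mumford \cite{mum}, the pair $(X,L)$ is {\it asymptotically Chow stable} if the Chow point of $X$, embedded by $|L^k|$, is stable for every $k\gg1$. The purpose of this notion is to single out varieties whose moduli can be constructed by geometric invariant theory, without reference to a particular embedding.

For this to give a moduli space, the asymptotically stable members of a family should form an open set. Stability is open for each fixed $k$, but the definition involves infinitely many $k$, and there is no evident relation between the corresponding open sets.

In the classical cases the difficulty does not arise, since all smooth members of the family are stable. This is so for curves of positive genus \cite{mum} and for canonically polarized surfaces \cite{gie}. Donaldson proved asymptotic stability when $c_1(L)$ contains a K\"ahler metric of constant scalar curvature and $\operatorname{Aut}(X,L)$ is discrete \cite{don1}. The analogous openness problem for K-stability and for these metrics is discussed in \cite{don2}. It has a positive answer for K-semistable Fano varieties \cite{blx}; see \cite{der}, \cite{zz} for results on other polarizations.

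On the negative side, Wang and Xu showed that the semistable limits of a degenerating family need not stabilize as $k$ grows \cite{wx}; these limits are singular. There are also smooth varieties with constant scalar curvature metrics that are destabilized, for all large $k$, by their own automorphisms \cite{osy}, \cite{dz}. These examples do not decide whether asymptotic stability is open and, as far as we know, this question has remained unsettled.

We show that the answer is negative, even for a family in which the smooth variety $X$ is fixed and only the line bundle moves. In the example (\ref{main.thm}) the base is an elliptic curve, and the members that are unstable at level $k$ are precisely the $k$-torsion points.

We work over ${\mathbb C}$, except in (\ref{modp.cor}).

\section{The examples}

\begin{say}[Versions of asymptotic stability]\label{versions}
Two definitions are in use. One asks that $(X,L^k)$ be Chow stable either
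\begin{enumerate}
\item for every sufficiently large $k$, or
\item for every sufficiently divisible $k$.
\end{enumerate}
In both, one can replace stable by semistable, and the Chow point by the $m$th Hilbert point for $m\gg k$. Recall that Chow stability implies Hilbert stability and that Hilbert semistability implies Chow semistability (cf.\ \cite{rt}). {\it Unstable} means not semistable. The following result applies to all these versions at once.
\end{say}

\begin{thm}\label{main.thm}
Let $E$ be an elliptic curve. There are a smooth projective fivefold $X$, a morphism $f:X\to E$ and an ample line bundle $L$ on $X$ with the following property. For every $k\geq1$ and every $P\in\pic^0(E)$, the line bundle $L^k\otimes f^*P$ is very ample, and the resulting embedding of $X$ is
\begin{enumerate}
\item Chow stable if $P\not\cong\o_E$, and
\item Chow unstable if $P\cong\o_E$.
\end{enumerate}
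\end{thm}

\begin{cor}\label{main.cor}
In the family of pairs $(X,L\otimes f^*N)$ with $N\in\pic^0(E)$, each version of asymptotic stability or semistability in {\rm(\ref{versions})} holds if and only if $N$ is not torsion. Hence none of these conditions is open, constructible, or invariant under numerical equivalence.
\end{cor}

\begin{proof} Apply (\ref{main.thm}) with $P=N^k$. \end{proof}

\begin{say}[Outline]
We get $X$ by blowing up many codimension 2 subvarieties that lie on one divisor $D$. Filter the sections of $L^k\otimes f^*P$ by their order of vanishing along $D$, as in \cite{rt}. The highest conceivable order is attained only if $P$ is trivial; this use of torsion goes back to Zariski \cite{zar}.

The effect on the Chow weight is very small. In suitable units the weight grows like a cubic polynomial in $k$, and only the constant term depends on $P$. (The other terms are analogs of the invariants of \cite{fut}.) We choose the blow ups so that these other terms vanish, and so that the sign of the constant term depends on $P$. As in \cite{acgt}, the genera of auxiliary curves serve as free parameters.

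The main work is to show that no other filtration destabilizes when $P$ is nontrivial. This is done in Sections 3--4 by slicing an Okounkov body into boxes. It leads to a comparison between sums and integrals of concave functions, of the kind familiar from toric varieties \cite{ono}.
\end{say}

The numerical input is the following. It is proved in Section 5.

\begin{prop}\label{data.prop}
There are rational numbers $b,\rho_1,\rho_2$ and convex piecewise linear functions $\psi_1,\psi_2$ on $[0,1]$, with rational slopes and break points, such that:
\begin{enumerate}
\item $\psi_1,\psi_2$ have no common break point and vanish in a neighborhood of $[0,0.99]$.
\item $\psi_1(1)<0.01$, \ $0.66<\psi_2(1)<0.67$, \ $\rho_1=7/4$ and $1<\rho_2<1.4$.
\item Let $K$ run through the common denominators of the break points, and set
$$
h_i=6i(i+1)\prod_{l=1,2}\Bigl(1-\frac{K\psi_l(i/K)}{K-\rho_l}\Bigr),
\qquad M_K=\sum_{i=1}^K(i-bK)h_i .
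$$
Then $M_K$ converges to a number $M$ with $\frac12<M<1$.
\end{enumerate}
\end{prop}

\begin{say}[Construction]\label{constr}
Let $t_1<\dots<t_s$ be the break points of $\psi_1$ and $\psi_2$. Choose positive integers $n,d$ such that the $nt_j$, the $d\rho_l$ and the slopes of the $d\psi_l$ are integers. Let $C_l$ be a smooth projective curve of genus $d\rho_l+1$ and set
$$
Y=E\times\p^2\times C_1\times C_2 .
$$
Let $A$ be the sum of the pull backs of divisors of degree $nd$ on $C_1$ and on $C_2$. From now on we omit pull backs from the notation.

Fix a double cover $\gamma:E\to\p^1$ and view $\p^2$ as the space of effective divisors of degree 2 on $\p^1$. The map $(x,y)\mapsto(x,\gamma(x)+y)$ embeds $E\times\p^1$ into $E\times\p^2$. Thus we get a smooth divisor
$$
D\cong E\times\p^1\times C_1\times C_2\subset Y.
$$
Its class is $H=\gamma^*\o(2)\boxtimes\o_{\p^2}(1)$, and $H|_D=\gamma^*\o(3)\boxtimes\o_{\p^1}(1)$.

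If the slope of $\psi_l$ increases by $\delta$ at $t_j$, let $B_j$ be a union of $d\delta$ fibers of $Y\to C_l$. We take all these fibers distinct, so $D+\sum B_j$ has simple normal crossings. Starting with $(X_0,D_0)=(Y,D)$, let $X_j\to X_{j-1}$ be the blow up of
$$
D\cap B_j\subset D\cong D_{j-1},
$$
with exceptional divisor $F_j$. Let $D_j\cong D$ be the birational transform of $D_{j-1}$; its class is $H-F_1-\dots-F_j$. Finally set
$$
X=X_s\quad\mbox{and}\quad L=\o_X\Bigl(nH+A-\sum_j n(1-t_j)F_j\Bigr).
$$
Let $\pi:X\to Y$ and $f:X\to E$ be the projections. We prove (\ref{main.thm}) for all $k$ beyond a bound that does not depend on $P$. It then suffices to replace $L$ by a power.
\end{say}

\begin{lem}\label{ample.lem}
$L$ is ample. Hence, for $k\gg1$, all the $L^k\otimes P$ are very ample.
\end{lem}

\begin{proof}
Set $t_0=0$ and $t_{s+1}=1$. We show by induction that
$$
L_j=nt_{j+1}H+A-\sum_{r\leq j}n(t_{j+1}-t_r)F_r
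$$
is ample on $X_j$. This is clear for $j=0$, and $L_j=L_{j-1}+n(t_{j+1}-t_j)D_j$. The restriction $L_j|_{D_j}$ is a product of line bundles of positive degree on the four factors; the degree on $C_l$ is $nd(1-\psi_l(t_{j+1}))$. So $L_j$ is nef, and has positive degree on every subvariety that meets $D_j$. Every curve contracted by $X_j\to X_{j-1}$ meets $D_j$. Thus a subvariety disjoint from $D_j$ is finite over $X_{j-1}$, and $L_j$ is ample on it. Conclude by the Nakai criterion.
\end{proof}

\begin{say}[Sections]\label{sections}
Fix $k\gg1$ and $P$. Set $K=nk$ and $V=H^0(X,L^k\otimes P)$. We say that a section has {\it depth} $i$ if it vanishes to order $K-i$ along $D_s$. Let $U_i\subset V$ be the space of sections of depth $\leq i$. For $0\leq i\leq K$ set
$$
\Lambda_i=\o_D\Bigl(iH+kA-\sum_j(i-Kt_j)_+B_j\Bigr)\otimes P,
$$
where $x_+=\max(x,0)$. This is a product of line bundles on $E,\p^1,C_1,C_2$, whose degrees are the entries of $q(i)$, where
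\begin{equation}\label{degrees}
q(x)=\bigl(6x,\ x,\ dK(1-\psi_1(x/K)),\ dK(1-\psi_2(x/K))\bigr).
\end{equation}
Thus $h^0(\Lambda_i)=\beta h_i$ for $i\geq1$, where $\beta=h^0(C_1\times C_2,kA)=d^2(K-\rho_1)(K-\rho_2)$.
\end{say}

\begin{lem}\label{sections.lem} For $k\gg1$ and every $P$ the following hold.
\begin{enumerate}
\item $U_i=H^0(Y,\o(iH+kA)\otimes P)$ for $i\leq Kt_1$. In particular $U_{-1}=0$ and $\dim U_1=12\beta=\beta h_1$.
\item The leading term along $D$ gives injections $U_i/U_{i-1}\to H^0(D,\Lambda_i)$, which are bijective for $i\geq2$.
\item If $P\not\cong\o_E$ then $U_0=0$ and $U_1\cong H^0(D,\Lambda_1)$. If $P\cong\o_E$ then $\dim U_0=\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cU_i=\pi_*\bigl(L^k(-(K-i)D_s)\bigr)\otimes P$. This is $\o_Y(KH+kA)\otimes P$ times the ideal of functions with order $\geq K-i$ along $D$ and order $\geq K(1-t_j)$ along each $D\cap B_j$. If $x,y_j$ are local equations of $D,B_j$, this ideal is generated by the monomials $x^{K-r}\prod_j y_j^{(r-Kt_j)_+}$ with $r\leq i$. This gives (1) and shows that $\cU_i/\cU_{i-1}\cong\Lambda_i$.

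By the K\"unneth formula, $H^1(\cU_1)=0$ and $H^1(\Lambda_i)=0$ for $i\geq 1$. So $H^1(\cU_i)=0$ for $i\geq1$, which gives (2). Finally, $\cU_0=\o_Y(kA)\otimes P$ has no cohomology if $P\not\cong\o_E$, and has $\beta$ independent sections otherwise.
\end{proof}

\section{Instability for the trivial twist}

\begin{say}[Filtrations]\label{filtr}
A {\it filtration} of a finite dimensional vector space $V$ is a function $\lambda:V\setminus\{0\}\to\z$ such that $V^y=\{\lambda\geq y\}\cup\{0\}$ is a subspace for every real $y$. A basis is {\it adapted} if every $V^y$ is spanned by a part of it. Let $\bl$ be the average of $\lambda$ over an adapted basis. Subspaces and quotients inherit filtrations, and the total weight $\bl\cdot\dim V$ is additive in exact sequences.

Let $\Lambda$ be ample on a projective variety $W$. A {\it ring filtration} of $\Lambda$ consists of filtrations $\lambda_m$ of $H^0(W,\Lambda^m)$ for $m\gg1$, such that
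$$
\lambda_{m+m'}(uu')\geq\lambda_m(u)+\lambda_{m'}(u')\quad\mbox{and}\quad |\lambda_m|=O(m).
$$
Its {\it mean} is $\lim\bl_m/m$; the limit exists by \cite{bc}. By passing to powers this extends to $\q$-line bundles.

If $W\subset\p(V^*)$, a filtration $\lambda$ of $V$ {\it generates} a ring filtration of $\o_W(1)$. Here $\lambda_m(u)\geq y$ means that $u$ is a sum of products $u_1\cdots u_m$ with $\sum\lambda(u_j)\geq y$. Let $e_W(\lambda)$ be its mean. Mumford's numerical criterion \cite[2.9, 2.11]{mum} says that $W$ is Chow stable if and only if
\begin{equation}\label{criterion}
e_W(\lambda)>\bl\quad\mbox{for every nonconstant $\lambda$.}
\end{equation}
Semistability corresponds to the weak inequality.
\end{say}

\begin{prop}\label{unstable.prop}
$(X,L^k)$ is Chow unstable for $k\gg1$.
\end{prop}

\begin{proof}
Let $\lambda$ be minus the depth. By (\ref{sections.lem}), an adapted basis has $\beta$ elements of depth 0, $\beta(h_1-1)$ of depth 1 and $\beta h_i$ of depth $i\geq2$. Since $M<1$,
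$$
\bl=-bK+\frac{1-M_K}{\sum h_i}>-bK .
$$
The generated filtration $\lambda_m$ is at most minus the depth on $H^0(L^{mk})$. The same formula, with $mK$ in place of $K$, therefore gives $e_X(\lambda)\leq-bK$.
\end{proof}

\section{Filtrations on products of curves}

We start with a quantitative form of Mumford's theorem on curves \cite[4.15]{mum}. The point is that the constant does not depend on the genus or on the number of points. Weighted pointed curves are treated in general in \cite{lw}.

\begin{lem}\label{curve.lem}
Let $C$ be a smooth curve of genus $g\geq1$, embedded by a complete linear system $V$ of degree $a\geq\max(192,4g)$. For a filtration $\lambda$ of $V$ and $p\in C$ we have $e_p(\lambda)=\max\{\lambda(u):u(p)\neq0\}$, and
$$
e_C(\lambda)-\bl\geq\frac1{4a}\sum_{p\in C}\bigl(\max\lambda-e_p(\lambda)\bigr).
$$
\end{lem}

\begin{proof}
The formula for $e_p$ is clear. Let $T$ denote the sum, $y_0=\min\lambda$ and $y_1=\max\lambda$. All integrals are over $[y_0,y_1]$. Let $b_p(y)$ be the multiplicity of $p$ in the base locus of $V^y$, and $\hat b_p$ the largest convex function $\leq b_p$. Set
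$$
\delta=a-\sum_p b_p\quad\mbox{and}\quad\hat\delta=a-\sum_p\hat b_p .
$$
By \cite[2.6]{mum}, $2a(y_1-e_C(\lambda))$ is the total multiplicity of the ideal on $C\times{\mathbb A}^1$ generated by the $t^{y_1-\lambda(u)}u$. At $(p,0)$ this is a monomial ideal of multiplicity $2\int\hat b_p$. Therefore
$$
a\bigl(e_C(\lambda)-\bl\bigr)=\int\Bigl(\hat\delta(y)-a\,\frac{\dim V^y}{\dim V}\Bigr)dy .
$$
Note that $a/\dim V\leq4/3$. By Riemann--Roch and Clifford's theorem, $a\dim V^y/\dim V$ is at most $\delta(y)$ if $\delta(y)\geq3$, and at most 3 otherwise. Let $\ell$ be the length of the interval $\{\delta\leq2\}$ and $\Gamma=\int(\hat\delta-\delta)$. Then
$$
a\bigl(e_C(\lambda)-\bl\bigr)\geq\Gamma-3\ell,
$$
and it is enough to prove that $\Gamma\geq T/2$ and $\Gamma\geq6\ell$.

Consider a maximal interval on which $b_p$ is a positive constant. At its left end $b_p$ jumps by at least 1, so the integral of $b_p-\hat b_p$ over the interval is at least half of its length. These intervals cover $(e_p(\lambda),y_1]$, hence $\Gamma\geq T/2$.

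Let $y'=\min_pe_p(\lambda)$. If $y_1-y'\geq12\ell$ then $\Gamma\geq T/2\geq6\ell$. Otherwise, since $\hat\delta$ is concave and nonnegative with $\hat\delta(y')=a$, we have $\hat\delta(y)\geq a(y_1-y)/12\ell$ on $[y_1-\ell,y_1]$. So $\Gamma\geq a\ell/24-2\ell\geq6\ell$.
\end{proof}

\begin{say}[Centers of mass]\label{mass}
Let $V$ be Hermitian with orthonormal basis $u_a$, and let $W\subset\p(V^*)$ be a subvariety. Let $\mu_W$ be the matrix of the mean values of $u_a\bar u_b/\sum|u_c|^2$ for the Fubini--Study volume of $W$. We use two facts from the Kempf--Ness theory of Chow points \cite{kn}, \cite{zha}, \cite{wan}.
\begin{enumerate}
\item If the basis is adapted to $\lambda$ then $e_W(\lambda)\geq\sum\lambda(u_a)(\mu_W)_{aa}$. Equality holds only if the one parameter group $u_a\mapsto t^{\lambda(u_a)}u_a$ preserves $W$.
\item Let $c_j>0$ be rational numbers with sum 1, such that $\sum c_je_{W_j}(\lambda)>\bl$ for every nonconstant $\lambda$. Then $\sum c_j\mu_{W_j}=\operatorname{Id}/\dim V$ for some Hermitian metric on $V$.
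\end{enumerate}
Note that every filtration has an adapted orthonormal basis, and that $\mu_{W\times W'}=\mu_W\otimes\mu_{W'}$ for a Segre product.
\end{say}

\begin{lem}\label{product.lem}
Let $(W,\Lambda)$ be a product of polarized varieties. Assume that each factor is a projective space, or a smooth curve of genus $g\geq1$ and degree $\geq2g+1$. Let $\lambda$ be a filtration of $H^0(W,\Lambda)$.
\begin{enumerate}
\item $e_W(\lambda)\geq\bl$. If equality holds then $\lambda$ is the weight filtration of a ${\mathbb C}^*$-action on $(W,\Lambda)$.
\item Assume that one factor is a curve $C$ of genus $g\geq1$ and degree $a\geq\max(192,4g)$. Let $W_j$ be distinct fibers of $W\to C$, and let $0\leq c_j\leq1/4a$ with $\sum c_j<1$. Then
$$
\bigl(1-\textstyle\sum c_j\bigr)e_W(\lambda)+\sum c_je_{W_j}(\lambda)\geq\bl .
$$
\end{enumerate}
\end{lem}

\begin{proof}
Each factor has a metric for which $\mu$ is scalar. For projective spaces this holds by symmetry, and for curves by \cite[4.15]{mum} and (\ref{mass}.2). Now (1) follows from (\ref{mass}.1) for the product metric.

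In (2) we may assume by continuity that the $c_j$ are rational and $0<c_j<1/4a$. If $W=C$ and $\lambda$ is nonconstant, the inequality is strict. This follows from (\ref{curve.lem}) if the sum there is positive, and otherwise the left hand side equals $\max\lambda$. In general, use the metric given by (\ref{mass}.2) on the factor $C$. Then $(1-\sum c_j)\mu_W+\sum c_j\mu_{W_j}$ is scalar, and (\ref{mass}.1) applies again.
\end{proof}

\begin{say}[Concave transforms]\label{okounkov}
A full flag of smooth subvarieties of a smooth variety $W$ defines a valuation $\nu$ on sections, with values in $\z^{\dim W}$. The Okounkov body $\Delta(\Lambda)$ is the closure of the set of all $\nu(u)/m$ with $0\neq u\in H^0(\Lambda^m)$; see \cite{lm}. Given a ring filtration, the closure of
$$
\bigl\{(\nu(u)/m,\,y):y\leq\lambda_m(u)/m\bigr\}
$$
is the region below the graph of a bounded concave function $G$ on $\Delta(\Lambda)$. By \cite{bc}, \cite{wn}, the mean of the filtration is the mean value of $G$.

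On a product of curves, use the flag obtained by fixing one coordinate after the other. If $\Lambda$ is a product of line bundles of positive degrees $q_1,\dots,q_r$, then $\Delta(\Lambda)$ is the box $\prod[0,q_a]$. Its points are the coordinatewise products $qy$ with $y\in[0,1]^r$.
\end{say}

The next argument, coupling the uniform measures on two Okounkov bodies, is a simple case of a method of H.~Chen \cite{che}.

\begin{lem}\label{superadd.lem}
Let $\Lambda,\Lambda'$ be ample product line bundles on a product of curves. Let $\lambda,\lambda',\lambda''$ be ring filtrations of $\Lambda,\Lambda',\Lambda\otimes\Lambda'$ with means $e,e',e''$. If $\lambda''_m(uu')\geq\lambda_m(u)+\lambda'_m(u')$ for all $u,u'$, then $e''\geq e+e'$.
\end{lem}

\begin{proof}
We have $G''((q+q')y)\geq G(qy)+G'(q'y)$. Integrate over $y\in[0,1]^r$.
\end{proof}

Imposing vanishing along fibers can increase the mean, but the increase is controlled by the Chow weight.

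\begin{lem}\label{vanish.lem}
Let $\Lambda$ be a very ample product line bundle on $D=E\times\p^1\times C_1\times C_2$. Let $W_1,\dots,W_r$ be distinct fibers of the projections to $C_1$ and $C_2$. Assume that the degree of $\Lambda$ on $C_l$ is at least $\max(192,4g(C_l),r)$. Let $B=\sum\ell_jW_j$ be a $\q$-divisor with $0\leq\ell_j\leq\ell$ such that $\Lambda(-B)$ is ample.

Let $\lambda$ be a filtration of $H^0(\Lambda)$, and consider a ring filtration of $\Lambda$ which is at least the one generated by $\lambda$. Let $e$ be its mean, and $e'$ the mean of its restriction to $\Lambda(-B)$. Then
$$
e'\leq e+8\ell\,(e-\bl).
$$
\end{lem}

\begin{proof}
For rational $\epsilon\in[0,1]$ let $e(\epsilon)$ be the mean for $\Lambda(-\epsilon B)$. This is a concave function by (\ref{superadd.lem}). Set $f_j=e_{W_j}(\lambda)$, and let $a_j$ be the degree of $\Lambda$ on the curve over which $W_j$ is a fiber. We claim that
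\begin{equation}\label{deriv}
e(\epsilon)\leq e+\epsilon\sum_j\frac{\ell_j}{a_j}(e-f_j)+O(\epsilon^2).
\end{equation}

Take $m$ large and divisible and set $N=h^0(\Lambda^m)$. Go from $0$ to $\epsilon mB$ by adding one fiber at a time. A step from $B'$ to $B'+W_j$ gives a subquotient $Q$ of $H^0(\Lambda^m)$ which embeds into $H^0(W_j,\Lambda^m(-B'))$. So $\dim Q\leq(1+o(1))N/ma_j$. Since $\Lambda^{\epsilon m}(-B')$ is globally generated, it has a section $u$ that does not vanish on $W_j$, and the weight of $u$ is $O(\epsilon m)$. Multiplication by $u$ embeds $H^0(W_j,\Lambda^{(1-\epsilon)m})$ into $Q$, and it lowers the weights of the generated filtration by at most $O(\epsilon m)$. The image has codimension $O(\epsilon N/m)$ and all weights are $O(m)$. Hence $Q$ has total weight at least $(N/a_j)(f_j-O(\epsilon)-o(1))$.

There are $\epsilon m\ell_j$ steps that involve $W_j$. Adding up, and letting $m\to\infty$, we get
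$$
e\geq\Bigl(1-\epsilon\sum\frac{\ell_j}{a_j}\Bigr)e(\epsilon)+\epsilon\sum\frac{\ell_j}{a_j}f_j-O(\epsilon^2),
$$
which is (\ref{deriv}). By concavity, $e'-e\leq\sum(\ell_j/a_j)(e-f_j)$.

Apply (\ref{product.lem}.2) to the fibers over $C_1$, with $c_j=\ell_j/4\ell a_j$. Since $e\geq e_D(\lambda)$, it gives $\sum c_j(e-f_j)\leq e-\bl$. So these fibers contribute at most $4\ell(e-\bl)$. The same holds over $C_2$.
\end{proof}

\section{Stability for nontrivial twists}

In this section $P\not\cong\o_E$, and $\lambda$ is any filtration of $V=H^0(X,L^k\otimes P)$. We prove (\ref{criterion}) for $k\gg1$. All implied constants depend only on the data of (\ref{constr}).

\begin{say}[Slices]\label{slices}
For $1\leq i\leq K$, let $\bl_i$ be the average of the induced filtration on $U_i/U_{i-1}=H^0(D,\Lambda_i)$. Then
\begin{equation}\label{average}
\bl=\frac{\sum h_i\bl_i}{\sum h_i}.
\end{equation}
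By (\ref{sections.lem}.2) for $mk$ and $P^m$, the space $H^0(D,\Lambda_i^m)$ is a subquotient of $H^0(X,(L^k\otimes P)^m)$. So the ring filtration generated by $\lambda$ induces a ring filtration of $\Lambda_i$. Let $e_i$ be its mean. It is at least the filtration generated by $H^0(D,\Lambda_i)$, hence (\ref{product.lem}.1) gives
$$
\delta_i:=e_i-\bl_i\geq0 .
$$

The leading term of a product is the product of the leading terms. If the interior of $[i-2r,i]$ contains no $Kt_j$, then $\Lambda_i\otimes\Lambda_{i-2r}=\Lambda_{i-r}^2$, and (\ref{superadd.lem}) gives
\begin{equation}\label{local.conc}
e_i\leq2e_{i-r}-e_{i-2r}.
\end{equation}
Across the break points we have a weaker inequality. For $1\leq r<i<K$,
$$
\Lambda_r^{K-i}\otimes\Lambda_K^{i-r}=\bigl(\Lambda_i(-B)\bigr)^{K-r},
$$
where $B=\sum\ell_jB_j|_D$ and $0\leq\ell_j\leq K(1-t_j)\leq K/100$. Thus (\ref{superadd.lem}) and (\ref{vanish.lem}) give
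\begin{equation}\label{chord}
\frac{(K-i)e_r+(i-r)e_K}{K-r}\leq e_i+0.08\,K\delta_i .
\end{equation}
\end{say}

\begin{say}[A lower bound for $e_X(\lambda)$]\label{lower}
Use the flag on $X$ that starts with $D_s$ and continues as in (\ref{okounkov}), ending at a point outside the $B_j$. Replace the first coordinate by the depth $x=K-\ord_{D_s}(u)/m$. By (\ref{sections.lem}), the Okounkov body of $L^k\otimes P$ is
$$
\Delta=\bigl\{(x,q(x)y):0\leq x\leq K,\ y\in[0,1]^4\bigr\},
$$
with $q(x)$ as in (\ref{degrees}). Divide Lebesgue measure by $d^2K^2$. The slice of $\Delta$ at $x$ then has volume
$$
w(x)=6x^2\prod_l\bigl(1-\psi_l(x/K)\bigr).
$$
The coefficient of $K^4$ in $M_K$ vanishes, which says that $\int xw=bK\int w$.

Let $G$ be the concave function on $\Delta$ defined by $\lambda$. On the slice $x=i$ it is at least the concave function of the induced ring filtration of $\Lambda_i$. Since $q(x)$ is affine on $[i,i+1]$, we obtain
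\begin{equation}\label{cell}
\int_{i\leq x\leq i+1}G\ \geq\int_i^{i+1}\bigl((i+1-x)e_i+(x-i)e_{i+1}\bigr)w(x)\,dx
\end{equation}
for $1\leq i<K$. For $i=1$ the right hand side is $\frac{11}2e_1+\frac{17}2e_2$.

There are no sections of depth 0, so the region $x\leq1$ needs a different argument. For $i=1,2$ the region $x\leq i$ has volume $2i^3$. By (\ref{sections.lem}.1) it is the Okounkov body of the product line bundle $\o(iH+kA)\otimes P$ on $Y$, whose space of sections is $U_i$. Since $h_1=12$ and $h_2=36$, (\ref{product.lem}.1) gives
\begin{align}
\int_{x\leq1}G&\ \geq\ 2\,e_Y(\lambda|_{U_1})\ \geq\ 2\bl_1,\label{cap1}\\
\int_{x\leq2}G&\ \geq\ 16\,e_Y(\lambda|_{U_2})\ \geq\ 4\bl_1+12\bl_2 .\label{cap2}
\end{align}

Thus we have two estimates for the region $x\leq2$. Take (\ref{cap2}) with weight $\theta$, and the sum of (\ref{cap1}) and (\ref{cell}) with weight $1-\theta$. On the rest of $\Delta$ use (\ref{cell}). The result is
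$$
\int_\Delta G\ \geq\ \sum_{i=1}^K\omega_ie_i-(2+2\theta)\delta_1-12\theta\delta_2,
$$
where
$$
\omega_1=\tfrac{15}2-\tfrac72\theta,\qquad\omega_2=25+\tfrac72\theta,\qquad
\omega_i=\int_0^K(1-|x-i|)_+\,w(x)\,dx\quad(i\geq3).
$$
These satisfy $\sum\omega_i=\int w$ and $\sum(i-bK)\omega_i=\frac12+\frac72\theta$. Set
$$
\kappa=\frac{\int w}{\sum h_i}\quad\mbox{and}\quad\sigma_i=\kappa h_i-\omega_i,
$$
and define $\theta$ by $\frac12+\frac72\theta=\kappa M_K$. Since $\kappa\to1$ and $\frac12<M<1$, we have $0<\theta<\frac17$ for $k\gg1$. This choice makes
\begin{equation}\label{moments}
\sum\sigma_i=\sum i\sigma_i=0 .
\end{equation}
Subtracting (\ref{average}), we conclude that
\begin{equation}\label{basic}
\bigl(e_X(\lambda)-\bl\bigr)\int w\ \geq\ -\sum\sigma_ie_i+\tfrac12\sum\kappa h_i\delta_i .
\end{equation}
\end{say}

\begin{claim}\label{signs.claim}
For $k\gg1$ one can change the $\sigma_i$, preserving {\rm(\ref{moments})} and {\rm(\ref{basic})}, so that for some $2\leq i_0<K$
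$$
\sigma_i>0\ \mbox{ for }\ i\leq i_0,\qquad -5\kappa h_i/K\leq\sigma_i\leq0\ \mbox{ for }\ i_0<i<K .
$$
\end{claim}

\begin{proof}
Set
$$
v(t)=6t^2\prod_l(1-\psi_l(t)),\qquad R(t)=\frac1t-\sum_l\frac{\rho_l\psi_l(t)}{1-\psi_l(t)} .
$$
Then $w(x)=K^2v(x/K)$ and $h_i=w(i)\bigl(1+R(i/K)/K\bigr)+O(1)$. By the trapezoid rule,
$$
\kappa=1-\frac{\bar R}K+O(K^{-2}),\quad\mbox{where}\quad
\bar R=\frac{\frac12v(1)+\int_0^1vR}{\int_0^1v}.
$$
The bounds (\ref{data.prop}.1--2) give $-1.9<R<1.02$ on $[0.99,1]$ and
$$
0.98<\tfrac12v(1)<1.02,\qquad2.82<\textstyle\int vR<3.06,\qquad1.94<\int v\leq2 .
$$
Hence $1.9<\bar R<2.2$.

Clearly $\sigma_1,\sigma_2>0$. For $3\leq i\leq0.99K$ we have $\sigma_i=6\kappa i(i+1)-6i^2-1$. This is concave in $i$ and positive at $i=3$. So it is positive up to some $i_0=K/\bar R+O(1)$ and nonpositive afterwards. For $i_0<i<K$,
$$
\sigma_i=\frac{w(i)}K\bigl(R(i/K)-\bar R\bigr)+\frac{w'(i-0)-w'(i+0)}6+O(1).
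$$
Here $w(i)$ has order $K^2$. The difference $R-\bar R$ is always $>-4.1$, and it is $<-0.7$ on $[0.9,1]$. The second term is nonnegative, is $O(K)$, and vanishes unless $i$ is one of the $Kt_j$. So the required inequalities hold, except that $\sigma_i$ may be positive, of size $O(K)$, for $i=Kt_j$.

Fix $c>0$ such that each interval $[t_j-2c,t_j)$ lies in $[0.9,1]$ and contains no break point. If $\sigma_i>0$ for $i=Kt_j$, estimate $e_i$ in (\ref{basic}) by the average of (\ref{local.conc}) over $1\leq r\leq cK$. This makes $\sigma_i$ zero and preserves (\ref{moments}). The other coefficients that are affected change by $O(1)$, and they satisfy the required inequalities with a margin of order $K$.
\end{proof}

\begin{say}[Proof of (\ref{main.thm})]
Part (2) is (\ref{unstable.prop}). For (1), let $\ell$ be the affine function such that $\ell(K)=e_K$ and $\ell(i)\geq e_i$ for $1\leq i\leq i_0$, with equality for at least one such $i$. By (\ref{chord}),
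\begin{equation}\label{above.line}
e_i\geq\ell(i)-0.08\,K\delta_i\quad\mbox{for }i_0<i<K .
\end{equation}
By (\ref{moments}) we can replace $e_i$ by $e_i-\ell(i)$ in (\ref{basic}). Using (\ref{signs.claim}), we obtain
$$
\bigl(e_X(\lambda)-\bl\bigr)\int w\ \geq\ \sum_{i\leq i_0}\sigma_i\bigl(\ell(i)-e_i\bigr)+\tfrac1{10}\sum_{i=1}^K\kappa h_i\delta_i\ \geq\ 0 .
$$
This proves semistability.

Assume now that $e_X(\lambda)=\bl$; we show that $\lambda$ is constant. All the $\delta_i$ vanish, and $e_i=\ell(i)$ for $i\leq i_0$. Since $0<\theta<1$, equality also holds in (\ref{cap1}), in (\ref{cap2}), and in (\ref{cell}) for $i=1$.

The space $U_1$ is a complete linear system both on $Y$ and on $D$, and equality holds in (\ref{product.lem}.1) for both. A ${\mathbb C}^*$-action on $Y$ comes from $\p^2$, so the weight multiplicities of $\lambda|_{U_1}$ are multiples of $\frac13\dim U_1$. A ${\mathbb C}^*$-action on $D$ comes from $\p^1$, so they are also multiples of $\frac12\dim U_1$. Hence $\lambda$ is constant on $U_1$, and we may assume that it is 0 there.

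Then $G\geq0$ on the region $x\leq1$, and its integral over this region is 0. So the concave function $G$ vanishes on an open set, and therefore $G\leq0$ everywhere. This implies that $\lambda\leq0$ on $V$.

On the other hand, the two expressions for $\int_{x\leq2}G$ give $\frac{17}2e_2=12e_2$. Thus $e_1=e_2=0$ and $\ell$ is identically 0. Together with (\ref{above.line}), this shows that $\bl_i=e_i\geq0$ for every $i$. Hence $\bl\geq0$, and so $\lambda=0$.\qed
\end{say}

\begin{cor} Examples as in {\rm(\ref{main.thm})} exist in every dimension $\geq5$. \end{cor}

\begin{proof}
Multiply $X$ by curves of genus 2 and degree 5. A destabilizing filtration of $X$ pulls back to one of the product. If $X$ is stable, then so is the product by (\ref{mass}), since it has no nontrivial linear ${\mathbb C}^*$-action.
\end{proof}

\begin{cor}\label{modp.cor}
There is a smooth polarized fivefold over a number field which is asymptotically Chow stable, but whose reductions at almost all primes are not asymptotically Chow semistable.
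\end{cor}

\begin{proof}
Carry out (\ref{constr}) over a number field and use $L\otimes N$ with $N$ nontorsion. At almost every prime, the reduction is given by the same construction, and $N$ becomes torsion. The proofs of (\ref{ample.lem}), (\ref{sections.lem}) and (\ref{unstable.prop}) do not depend on the characteristic.
\end{proof}

\section{Choosing the blow ups}

It remains to prove (\ref{data.prop}). We first solve a limiting problem, where the last break point tends to 1. Then we make the solution exact using six small additional break points.

\begin{say}[Euler--Maclaurin expansion]
Write $z/(1-e^{-z})=\sum b_rz^r=1+\frac z2+\frac{z^2}{12}-\frac{z^4}{720}+\cdots$. For a function $\phi(t,z)$, polynomial in $z$ and continuous and piecewise polynomial in $t\in[0,1]$, set
$$
\cS(\phi)=\sum_rb_rz^r\int_0^1\partial_t^r\phi\,dt,\qquad
\cT(\phi)=\sum_rb_rz^r\,\partial_t^r\phi(1,z).
$$
The derivatives are taken piecewise. If $z=1/K$ and the break points lie in $\frac1K\z$, then $\cS(\phi)=\frac1K\sum_{i=1}^K\phi(i/K,z)$. Apply this to
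$$
\phi=\chi\cdot(1-\psi_1-\rho_1z)(1-\psi_2-\rho_2z),\quad\mbox{where}\quad\chi=6(t-b)\,t\,(t+z).
$$
We get $\cS(\phi)=z^4(1-\rho_1z)(1-\rho_2z)M_K$. Thus (\ref{data.prop}.3) is equivalent to
\begin{equation}\label{goal}
\cS(\phi)\equiv Mz^4\pmod{z^5}\quad\mbox{with}\quad\tfrac12<M<1 .
\end{equation}
\end{say}

\begin{say}[The limiting problem]\label{limit}
Fix $\rho_1=7/4$ and rational numbers $0.99<\tau_1<\dots<\tau_6<1$. Set $\xi=\sum(t-\tau_j)_+$. For small $\epsilon\geq0$, let $b$ be the barycenter of $t^2(1-\epsilon\xi)\,dt$ on $[0,1]$. For small $\eta>0$ consider
$$
\psi_1=\epsilon\xi+\frac cp\,(t-1+\eta)_+,\qquad\psi_2=\frac p\eta\,(t-1+\eta)_+,
$$
with parameters $c,p>0$. Write $\chi_\epsilon=(1-\epsilon\xi-\rho_1z)\chi$. As $\eta\to0$, the coefficients of $\cS(\phi)$ converge to those of
$$
\cS_0=(1-\rho_2z)\,\cS(\chi_\epsilon)-p\,\cT\bigl((t-1)\chi_\epsilon\bigr)+c\,\cT\bigl((t-1)^2\chi\bigr).
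$$
This is an affine function of $(\rho_2,p,c)$, and its constant term vanishes by the choice of $b$.

If $\epsilon=0$ then $b=\frac34$ and, modulo $z^5$,
\begin{align*}
\tfrac16\,\cS(\chi)&\equiv\tfrac1{12}z+\tfrac14z^2+\tfrac16z^3,\\
\tfrac16\,\cT\bigl((t-1)\chi\bigr)&\equiv\tfrac18z+\tfrac38z^2+\tfrac5{24}z^3-\tfrac1{30}z^4,\\
\tfrac16\,\cT\bigl((t-1)^2\chi\bigr)&\equiv\tfrac1{24}z^2+\tfrac1{24}z^3-\tfrac3{40}z^4 .
\end{align*}
The vanishing of the coefficients of $z,z^2,z^3$ in $\cS_0$ is then equivalent to
$$
p=\tfrac23,\qquad c=2\rho_2,\qquad\tfrac1{36}-\tfrac14\rho_2+\tfrac{11}{96}c=0 .
$$
The unique solution is $(\rho_2,p,c)=(\frac43,\frac23,\frac83)$, and for these values
$$
\tfrac16\,\cS_0\equiv\bigl(1-\tfrac74z\bigr)\bigl(-\tfrac19z^2-\tfrac{11}{36}z^3-\tfrac15z^4\bigr)+\tfrac19z^2+\tfrac19z^3-\tfrac15z^4\equiv\tfrac{97}{720}z^4 .
$$

The linear system remains nonsingular for small rational $\epsilon>0$. Its solution is rational and close to $(\frac43,\frac23,\frac83)$, and it gives $\cS_0\equiv M_0z^4$ with $M_0$ close to $\frac{97}{120}$. Fix such an $\epsilon$ for which
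$$
\tfrac12<M_0<1,\qquad\epsilon\xi(1)<0.01,\qquad0.66<p<0.67,\qquad1<\rho_2<1.4 .
$$
\end{say}

\begin{say}[Proof of (\ref{data.prop})]
Take a small rational $\eta$, and move the last break point of $\psi_1$ to a nearby rational number. The coefficients of $\cS(\phi)$ depend continuously on this point. Thus (\ref{data.prop}.1--2) hold, and $\cS(\phi)$ is a rational polynomial as close to $\cS_0$ as we like.

To remove the error, add $\psi=\sum\beta_j(t-\tau_j)_+$ to $\psi_1$, where $\sum\beta_j=\sum\beta_j\tau_j=0$. The function $\psi$ is supported in $[\tau_1,\tau_6]$, where $\psi_2=0$. So $\cS(\phi)$ changes by $-(1-\rho_2z)\cS(\psi\chi)$. Write $\chi=f_3+zf_2$, where $f_r$ is a polynomial of degree $r$ in $t$. Choose rational polynomials $f_5,f_4$ with $f_5''=f_3$ and $f_4''=f_2$. Integration by parts gives
$$
\cS(\psi\chi)\equiv\sum_j\beta_j\Bigl(f_5(\tau_j)+zf_4(\tau_j)-\frac{z^2}{12}f_3(\tau_j)-\frac{z^3}{12}f_2(\tau_j)\Bigr)\pmod{z^4}.
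$$
Now $1,t,f_2,f_3,f_4,f_5$ is a basis of the polynomials of degree $\leq5$, so their values at $\tau_1,\dots,\tau_6$ form an invertible matrix. Hence there are unique rational $\beta_j$ that make $\cS(\phi)$ divisible by $z^4$.

This matrix does not depend on $\eta$, so the $\beta_j$ tend to 0 with the error. Once $|\beta_j|<\epsilon$, the function $\psi_1+\psi$ is still convex, and its value at 1 is unchanged. The coefficient of $z^4$ tends to $M_0$. This proves (\ref{goal}).\qed
\end{say}

\section{Open problems}

In our family the polarization moves in a positive dimensional Picard variety. The method does not address the following.

\begin{ques} Is asymptotic Chow stability open in families of smooth varieties with $H^1(X,\o_X)=0$? Is it open for smooth surfaces? \end{ques}

The variety $X$ is ruled, and the factor $\p^1$ of $D$ is what makes the coefficients $\sigma_i$ in (\ref{signs.claim}) positive for small $i$.

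\begin{ques} Let $X$ be smooth and not uniruled. Does the asymptotic Chow stability of $(X,L)$ depend only on the numerical class of $L$? \end{ques}

\end{document}
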